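\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathcal D}
\newcommand{\ep}{\varepsilon}
\newcommand{\br}[1]{\langle #1\rangle}

\begin{document}
\title{Sums of two squares and lattice points in convex domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $r_2(n)$ count the ways of writing $n$ as a sum of two squares. We prove that $\sum_{n\le x}r_2(n)=\pi x+O(x^{281/900+\ep})$. Here $281/900=0.31222\ldots$, while the best earlier exponent, due to X.~Li and X.~Yang, is $0.31448\ldots$. We also determine the exact exponent in the lattice point problem for plane convex domains with positively curved boundary of H\"older class $C^k$, $2<k\le 5/2$. It is $k/(2k-1)$. The main tool is a weighted sixth moment estimate for the points of a lattice near a parabola.
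\end{abstract}
\maketitle

\section{Introduction}

The number of integer points in a large plane region is close to its area, and the size of the difference has been studied since the time of Gauss. The model case is the disc. Let $r_2(n)$ be the number of pairs $(a,b)\in\Z^2$ with $a^2+b^2=n$, and put
\[
E(x):=\sum_{0\le n\le x}r_2(n)-\pi x.
\]
The \emph{circle problem} asks for the least $\theta$ such that $E(x)=O(x^{\theta+\ep})$ for every $\ep>0$. G.~H.~Hardy \cite{hardy} showed that $\theta\ge 1/4$, and equality is conjectured. W.~Sierpi\'nski \cite{sier} had proved that $\theta\le1/3$.

More generally, for a compact convex set $\Omega\subset\R^2$, let
\[
E_\Omega(R):=\#(R\Omega\cap\Z^2)-R^2\operatorname{area}(\Omega).
\]
Sierpi\'nski's bound was extended by J.~G.~van der Corput \cite{vdc} as follows.

\begin{theorem}\label{vdcthm}
If the boundary of $\Omega$ is of class $C^2$ and has positive curvature, then $E_\Omega(R)=O(R^{2/3})$.
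\end{theorem}

Examples going back to V.~Jarn\'{\i}k \cite{jarnik} show that the exponent $2/3$ cannot be lowered in this generality. For smoother boundaries it can. The modern improvements all rest on the method of E.~Bombieri and H.~Iwaniec \cite{bi}, with which Iwaniec and C.~J.~Mozzochi \cite{im} obtained $\theta\le7/22$. M.~N.~Huxley \cite{huxley} reached $\theta\le 131/416=0.31490\ldots$, and proved $E_\Omega(R)=O(R^{131/208+\ep})$ for sufficiently smooth boundaries. J.~Bourgain and N.~Watt \cite{bw} brought decoupling into the problem, in a preprint that was later withdrawn. The best bound known to us is $\theta\le0.31448\ldots$, due to X.~Li and X.~Yang \cite{ly}.

Our first result improves this bound.

\begin{theorem}\label{circle}
For every $\ep>0$ and $x\ge1$,
\[
\sum_{0\le n\le x}r_2(n)=\pi x+O_\ep\bigl(x^{281/900+\ep}\bigr).
\]
\end{theorem}

Most of the gain comes from an estimate for general curves. Let $\rho(t):=t-\lfloor t\rfloor-\frac12$, and for a real function $f$ on an interval $I$ define
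\begin{equation}\label{defD}
\D=\D(f,I):=\sup_{w\in\R}\Bigl|\sum_{n\in I}\rho(f(n)+w)\Bigr|.
\end{equation}

\begin{theorem}\label{main}
Let $2<k\le5/2$ and $A,R\ge2$. Suppose that $I$ has length at most $AR$, that $f\in C^2(I)$, and that for $x,x'\in I$,
\begin{equation}\label{hyp}
A^{-1}\le R|f''(x)|\le A,\qquad R|f''(x)-f''(x')|\le A\Bigl(\frac{|x-x'|}{R}\Bigr)^{k-2}.
\end{equation}
Then $\D(f,I)=O_{A,k,\ep}\bigl(R^{k/(2k-1)+\ep}\bigr)$.
\end{theorem}

For $2<k<3$, a curve is of class $C^k$ if it is locally the graph of a function whose second derivative is H\"older continuous of order $k-2$.

\begin{corollary}\label{domains}
Let $2<k\le5/2$. If the boundary of $\Omega$ is of class $C^k$ and has positive curvature, then
\[
E_\Omega(R)=O\bigl(R^{k/(2k-1)+\ep}\bigr).
\]
In particular, $E_\Omega(R)=O(R^{5/8+\ep})$ for every smooth boundary of positive curvature.
\end{corollary}

The exponent $k/(2k-1)$ is best possible throughout this range.

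\begin{theorem}\label{sharp}
For each $2<k\le5/2$ there is a convex set $\Omega$, with boundary of class $C^k$ and positive curvature, such that
\[
\limsup_{R\to\infty}\frac{|E_\Omega(R)|\log R}{R^{k/(2k-1)}}=\infty.
\]
\end{theorem}

We comment on the proof and on what it borrows. As in \cite{bi,im}, the curve is cut into short arcs, each close to a parabola. An affine map takes the arc to a fixed parabola and $\Z^2$ to a translated lattice. The space of translated lattices was used for a related problem by N.~D.~Elkies and C.~T.~McMullen \cite{em}. That the lattices do not cluster is the ``second spacing problem'' of \cite{bi,im}. We treat it by their method of counting matrices, which turns out to need only H\"older continuity of the curvature.

The difference lies in the ``first spacing problem'', which we replace by a sixth moment estimate weighted by the number of lattice points near the arc. This estimate is a form of the refined decoupling of Guth, Iosevich, Ou and Wang \cite{giow}. A version for the cone is in \cite{ggghmw}, and weighted formulations are in \cite{clpy}. We derive the form that we need from the theorem of Bourgain and C.~Demeter \cite{bd}. The sum of the weights over all arcs is controlled by $\D$ itself, and it enters only to the power $1/3$. The resulting inequality can therefore be solved for $\D$.

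Section \ref{prelim} contains the quoted results and three elementary lemmas. The sixth moment is estimated in Section \ref{moment}. Theorem \ref{main} and Corollary \ref{domains} are proved in Section \ref{proofmain}, Theorem \ref{circle} in Section \ref{proofcircle}, and Theorem \ref{sharp} in Section \ref{proofsharp}. Some remaining questions are raised in Section \ref{conclusion}.

\section{Preliminary Results}\label{prelim}

We write $e(t):=e^{2\pi it}$. The number $\ep>0$ is arbitrarily small and may change from line to line.

The following is the decoupling theorem for the cone \cite[Theorem 1.2]{bd}, after a linear change of coordinates.

\begin{theorem}\label{decoupling}
Let $C\ge1$, and divide $[-\frac12,\frac12]$ into $B$ equal intervals $J_i$. Suppose that $g_i:\R^3\to\mathbb C$ has Fourier transform supported within distance $B^{-2}$ of
\[
\{\xi(1,t,t^2):\ C^{-1}\le|\xi|\le C,\ t\in J_i\}.
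\]
Then $\|\sum_ig_i\|_6\ll_{C,\ep}B^\ep\bigl(\sum_i\|g_i\|_6^2\bigr)^{1/2}$.
\end{theorem}

We need three facts about exponential sums. Let $I$ have length $O(R)$, let $1\le h\le R$, and suppose that $g''\asymp h/R$ on $I$. Then \cite[Theorem 2.2]{gk}
\begin{equation}\label{second}
\sum_{n\in I}e(g(n))\ll(Rh)^{1/2}.
\end{equation}
If also $g'''\ll h/R^2$ and $g^{(4)}\ll h/R^3$, and if $g'(x_j)=j$, then \cite[Lemma 3.6]{gk}
\begin{equation}\label{Bprocess}
\sum_{n\in I}e(g(n))=\sum_{j\in g'(I)}\frac{e(g(x_j)-jx_j+\frac18)}{\sqrt{g''(x_j)}}+O\bigl((R/h)^{1/2}+\log 2h\bigr).
\end{equation}
Finally, if $g^{(6)}$ is continuous and $|g^{(6)}|\asymp\lambda$ on an interval $J$ of length at most $N$, where $N\ge1$, then a theorem of D.~R.~Heath-Brown \cite[Theorem 1]{hb} gives
\begin{equation}\label{sixth}
\sum_{j\in J}e(g(j))\ll N^{\ep}\bigl(N\lambda^{1/30}+N^{29/30}+N^{14/15}\lambda^{-1/90}\bigr).
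\end{equation}

A \emph{grid} is a translate $\Lambda=L+v$ of a lattice $L\subset\R^2$. If $L$ has covolume $V$ and its shortest nonzero vector has length $\lambda(L)$, we put
\[
Y(L):=\sqrt V/\lambda(L),
\]
so that $Y(L)\gg1$.

\begin{lemma}\label{count}
A region of area $a$, bounded by a closed curve of length $p$, contains $a/V+O(1+p/\lambda(L))$ points of $\Lambda$.
\end{lemma}

\begin{proof}
Tile the plane by the parallelograms of a reduced basis of $L$. A disc of radius $\lambda(L)$ meets $O(1)$ of them, so the boundary meets $O(1+p/\lambda(L))$.
\end{proof}

\begin{lemma}\label{heights}
Let $0<d\le1\le T$, and put $m(u):=\min\bigl(|s|+|y-us|/d\bigr)$, the minimum being over $(s,y)\in L\setminus\{0\}$. For any $d$-separated set of points $u\in[-T,T]$,
\[
\sum_um(u)^{-2}\ll T^3V^{-1}Y(L)^2\log(2/d).
\]
The same bound holds for $d^{-1}\int_{-T}^Tm(u)^{-2}\,du$.
\end{lemma}

\begin{proof}
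By Minkowski's theorem, the minimum is attained at a vector $z=(s,y)$ with $|z|\ll T\sqrt{V/d}$. For fixed $z\neq0$,
\[
\sum_u\bigl(|s|+|y-us|/d\bigr)^{-2}\ll T^2|z|^{-2}.
\]
Indeed, if $|y|\le2T|s|$ the sum is $O(s^{-2})$, and otherwise it has $O(T/d)$ terms, each $O(d^2y^{-2})$. By Lemma \ref{count}, $L$ has $O(r/\lambda(L)+r^2/V)$ nonzero vectors of length at most $r$. Hence the sum of $|z|^{-2}$ over the relevant vectors is
\[
\ll\lambda(L)^{-2}+V^{-1}\log\bigl(2+TY(L)/d\bigr).
\]
This proves the first assertion, and the second follows by averaging.
\end{proof}

\begin{lemma}\label{dyadic}
There is a family of functions $\psi$, whose Fourier transforms are supported in $\frac12\le|\xi|\le2$ and are bounded in $C^\infty$, with the following property. Let $I$ have length $O(R)$, and for $K\ge1$ put
\[
T_K:=\sup_{w,\psi}\Bigl|\sum_{n\in I}\sum_{m\in\Z}\psi\bigl(K(m-f(n)-w)\bigr)\Bigr|.
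\]
Then, for $H\ge1$,
\begin{equation}\label{smoothing}
\D\ll\frac RH+\sum_{1\le K=2^j\le2H}T_K.
\end{equation}
Moreover,
\begin{gather}
T_K\ll\max_{K/2\le h\le2K}\Bigl|\sum_{n\in I}e(hf(n))\Bigr|,\label{Texp}\\
\sum_{n\in I}\sum_{m\in\Z}\bigl(1+K|m-f(n)|\bigr)^{-2}\ll\frac RK+\D.\label{near}
\end{gather}
\end{lemma}

\begin{proof}
Let $D(w)$ be the sum in \eqref{defD}. For $u\ge0$ we have $D(w+u)\le D(w)+O(Ru)$. Choose a Schwartz function $\eta\ge0$ of integral $1$ with $\widehat\eta$ supported in $[-1,1]$, and put $\eta_H(t):=H\eta(Ht)$. Let $C$ be such that $\int_{-C}^C\eta\ge\frac34$. On an interval of length $2C/H$ adjacent to a point where $|D|$ is nearly maximal, one of $\pm D$ is at least $\D-O(R/H)$. Thus
\[
\D\le2\sup|D*\eta_H|+O(R/H).
\]
Now
\[
D*\eta_H(w)=-\sum_{h\ne0}\frac{\widehat\eta(h/H)}{2\pi ih}\sum_{n\in I}e\bigl(h(f(n)+w)\bigr).
\]
Insert a smooth dyadic partition of unity in $h$, and use Poisson's formula in the form
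\[
\sum_m\psi(K(m-t))=K^{-1}\sum_h\widehat\psi(-h/K)e(ht).
\]
This gives \eqref{smoothing} and \eqref{Texp}.

The indicator function of an interval modulo $1$ is its length plus a difference of two translates of $\rho$. Hence $f(n)$ is within $t$ of an integer for $O(Rt+\D)$ values of $n$. Summing over $t=2^j/K$, we obtain \eqref{near}.
\end{proof}

\section{A Sixth Moment for Grids and Parabolas}\label{moment}

Fix $C_0\ge2$. Let $\mathcal A$ be the class of $C^1$ functions $\Phi(s,r)$ that vanish for $|s|\ge C_0$, whose Fourier transforms in $r$ are supported in $C_0^{-1}\le|\xi|\le C_0$, and that satisfy
\[
|\Phi(s,r)|+|\partial_s\Phi(s,r)|\le(1+|r|)^{-100}.
\]
Let $\delta,V>0$ and $\mu:=\delta/V$. For a grid $\Lambda=L+v$ of covolume $V$, define
\begin{align*}
G(\Lambda)&:=\sup_{\Phi\in\mathcal A}\Bigl|\sum_{(s,y)\in\Lambda}\Phi\Bigl(s,\frac{y-s^2}{\delta}\Bigr)\Bigr|,\\
M(\Lambda)&:=\mu Y(L)^2+\sum_{\substack{(s,y)\in\Lambda\\|s|\le4C_0}}\Bigl(1+\frac{|y-s^2|}{\delta}\Bigr)^{-2},
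\end{align*}
and define $S(L)\ge0$ by
\begin{equation}\label{defS}
S(L)^2:=\frac1{Y(L)^2}\int_{\R^2/L}\frac{G(L+v)^6}{M(L+v)^2}\,\frac{dv}{V}.
\end{equation}
Let $dL$ be the $SL_2(\R)$-invariant probability measure on the lattices of covolume $V$. The measure $V^{-1}dv\,dL$ on grids is invariant under affine maps of determinant $1$.

\begin{theorem}\label{mean}
If $\delta$ is sufficiently small in terms of $C_0$ and $\ep$, then
\[
\int S(L)^2\,dL\ll_{C_0,\ep}\delta^{-\ep}\mu.
\]
\end{theorem}

\begin{proof}
We keep the grid fixed at first and vary the parabola. Let $P$ range over the real polynomials of degree at most $2$, with Lebesgue measure $dP$ on the coefficients. Let $\br P$ be $1$ plus the largest modulus of a coefficient, and put $W(P):=\br P^{-20}$.

Choose $\psi_0$ with $\widehat\psi_0\in C_c^\infty(\R\setminus\{0\})$ and $\widehat\psi_0(\xi)=1$ for $(2C_0)^{-1}\le|\xi|\le C_0$. For an interval $J$, put
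\[
F_J(P):=\sum_{\substack{(s,y)\in\Lambda\\ s\in J}}\psi_0\Bigl(\frac{y-P(s)}\delta\Bigr),\qquad F_J^*(P):=\sup_{J'\subset J}|F_{J'}(P)|,
\]
where $J'$ runs over intervals.

Let $B$ be a large integer, to be chosen in terms of $C_0$ and $\ep$. Starting from $J_0:=[-2C_0,2C_0)$, divide intervals repeatedly into $B$ equal half-open parts, until their length $d$ satisfies $\delta^{1/2}\le d<B\delta^{1/2}$. All the intervals so obtained will be called \emph{standard}. Those of length $d$ are denoted by $\tau$, and their midpoints by $c_\tau$. Define
\begin{align*}
N_\tau(P)&:=\sum_{\substack{(s,y)\in\Lambda\\ s\in\tau}}\Bigl(1+\frac{|y-P(s)|}{B^2\delta}\Bigr)^{-2},\\
y_\tau(P)&:=\max_{(s,y)\in L\setminus\{0\}}\Bigl(\frac{|s|}d+\frac{|y-P'(c_\tau)s|}{B^2\delta}\Bigr)^{-2},
\end{align*}
and, for standard $J$,
\[
U_J:=\sum_{\tau\subset J}(N_\tau+y_\tau).
\]
A polynomial $Q$ of degree at most $2$ satisfies $d|Q'(c_\tau)|\le2\sup_\tau|Q|$. Therefore
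\begin{equation}\label{moderate}
U_J(P+Q)\le\Bigl(1+\frac{2\sup_J|Q|}{B^2\delta}\Bigr)^2U_J(P).
\end{equation}
Implied constants may depend on $B$, except in Step 2.

\medskip\noindent\emph{Step 1. The shortest intervals.} We claim that
\begin{equation}\label{zone}
F_\tau^*(P)^2\ll\br P^2U_\tau(P).
\end{equation}
Apply the affine map
\[
(s,y)\mapsto\Bigl(\frac{s-c_\tau}d,\ \frac{y-P(c_\tau)-P'(c_\tau)(s-c_\tau)}{\delta}\Bigr).
\]
The shortest vector of the new lattice has length $\gg y_\tau^{-1/2}$. Over an interval $J'\subset\tau$, the region between the graphs of $P$ and $P+\delta w$ becomes a region of perimeter $O(\br P+|w|)$, whose area is proportional to $|w|$. By Lemma \ref{count}, the number of its grid points, taken with the sign of $w$, is
\[
cw+O\bigl((\br P+|w|)(1+y_\tau^{1/2})\bigr),
\]
with $c$ independent of $w$. Since $\int\psi_0=0$, integration by parts in $w$ gives $F^*_\tau\ll\br P(1+y_\tau^{1/2})$. This proves \eqref{zone} if $y_\tau\ge1$. If $y_\tau<1$, multiply it by the trivial bound $F_\tau^*\ll N_\tau$.

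The mean of $N_\tau(P)$ over $v\in\R^2/L$ is $O(d\mu)$ for every $P$. In the notation of Lemma \ref{heights}, we have
\begin{equation}\label{ym}
y_\tau(P)\asymp\delta\,m(P'(c_\tau))^{-2}.
\end{equation}
Integrating first over the linear coefficient of $P$, we find that the integral of $y_\tau$ over $\br P\le T$ is $O(T^5d\mu Y(L)^2\log(1/\delta))$. There are $O(1/d)$ intervals $\tau$, so \eqref{zone} yields
\begin{equation}\label{bottom}
\int_{\R^2/L}\sum_\tau\int\frac{(F_\tau^*)^6}{U_\tau^2}\,W\,dP\,\frac{dv}V\ll\mu Y(L)^2\log(1/\delta).
\end{equation}

\medskip\noindent\emph{Step 2. Decoupling.} For standard $J$, put
\[
\mathcal I(J):=\int|F_J|^6U_J^{-2}W\,dP.
\]
Suppose that $J$ has midpoint $c$ and length $|J|\ge Bd$, and let $J_1,\dots,J_B$ be its parts. For $z=(z_0,z_1,z_2)\in\R^3$, put
\[
Q_z(s):=B^2\delta(z_0+z_1t+z_2t^2),\qquad t=(s-c)/|J|.
\]
Then $\sup_J|Q_z|\le2B^2\delta|z|$. Also $\br{Q_z}\ll1+|z|$, because $|J|^2\ge B^2\delta$. By \eqref{moderate}, replacing $P$ by $P+Q_z$ changes each of $U_J$, $U_{J_i}$ and $W$ by a factor $O((1+|z|)^{20})$ at most, in either direction, uniformly in $B$.

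Fix a Schwartz function $\zeta$ on $\R^3$, with $|\zeta|\ge1$ on the unit ball and $\widehat\zeta$ supported in the unit ball. The Fourier transform of $z\mapsto\zeta(z)F_{J_i}(P+Q_z)$ is supported within distance $1$ of the points $-B^2\xi(1,t,t^2)$, where $\xi\in\operatorname{supp}\widehat\psi_0$ and $t$ corresponds to a point of $J_i$. Write
\[
a_i:=\int|\zeta(z)F_{J_i}(P+Q_z)|^6\,dz.
\]
Theorem \ref{decoupling}, after rescaling, and H\"older's inequality give
\[
\int_{|z|\le1}|F_J(P+Q_z)|^6\,dz\ll B^{\ep/2}\Bigl(\sum_ia_i^{1/3}\Bigr)^3\le B^{\ep/2}\,U_J(P)^2\sum_i\frac{a_i}{U_{J_i}(P)^2}.
\]
Multiply by $W(P)U_J(P)^{-2}$, integrate over $P$, and substitute $P-Q_z$ for $P$ on both sides. The rapid decay of $\zeta$ absorbs the change in the weights, and we obtain $\mathcal I(J)\ll B^{\ep/2}\sum_i\mathcal I(J_i)$, with a constant independent of $B$. We now fix $B$ so large that
\begin{equation}\label{step}
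\mathcal I(J)\le B^{\ep}\sum_i\mathcal I(J_i).
\end{equation}

\medskip\noindent\emph{Step 3. Iteration.} By \eqref{step}, the sum of $\mathcal I(J)$ over the standard intervals of any one length is $O(\delta^{-\ep}\sum_\tau\mathcal I(\tau))$. Every subinterval of $J_0$ is a disjoint union of $O(\log(1/\delta))$ standard intervals and at most two subintervals of intervals $\tau$. Since $U_{J_0}\ge U_J$, it follows from \eqref{bottom} that
\begin{equation}\label{top}
\int_{\R^2/L}\int\frac{(F^*_{J_0})^6}{U_{J_0}^2}\,W\,dP\,\frac{dv}V\ll\delta^{-\ep}\mu Y(L)^2.
\end{equation}

\medskip\noindent\emph{Step 4. Return to the fixed parabola.} Let $\mathcal P$ be the set of polynomials $P(s)=a(s-b_1)^2+b_2$ with $1\le a\le2$ and $|b_1|,|b_2|\le1$. The map
\[
A_P(s,y):=\bigl(a^{1/3}(s-b_1),\,a^{-1/3}(y-b_2)\bigr)
\]
has determinant $1$, changes $Y$ by a bounded factor, and takes the graph of $P$ to $y=s^2$. For $P\in\mathcal P$ the slopes $P'(c_\tau)$ are bounded and $d$-separated. Thus Lemma \ref{heights} and \eqref{ym} give
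\begin{equation}\label{UM}
U_{J_0}(P)\ll M(A_P\Lambda)\log(1/\delta).
\end{equation}

Given $\Phi\in\mathcal A$, put $\widetilde\Phi(s,r):=\Phi(a^{1/3}(s-b_1),a^{-1/3}r)$. By the choice of $\psi_0$,
\[
\widetilde\Phi(s,r)=\int\widetilde\Phi(s,w)\psi_0(r-w)\,dw.
\]
Partial summation in $s$ then shows that
\[
G(A_P\Lambda)\ll\int(1+|w|)^{-100}F^*_{J_0}(P+\delta w)\,dw.
\]
By H\"older's inequality, \eqref{moderate} and \eqref{UM},
\[
\frac{G(A_P\Lambda)^6}{M(A_P\Lambda)^2}\ll\log^2(1/\delta)\int\Bigl(\frac{(F^*_{J_0})^6\,W}{U_{J_0}^2}\Bigr)(P+\delta w)\,\frac{dw}{(1+|w|)^2}.
\]
Divide by $Y(L)^2$, and integrate over $P\in\mathcal P$ and over all grids. By invariance, the left side becomes comparable with $\int S^2\,dL$. By \eqref{top}, the right side becomes $O(\delta^{-\ep}\mu)$.
\end{proof}

\section{Proofs of Theorem \ref{main} and Its Corollary}\label{proofmain}

The heart of the matter is the following estimate for the sums $T_K$ of Lemma \ref{dyadic}.

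\begin{proposition}\label{key}
Assume the hypotheses of Theorem \textup{\ref{main}}, and let $R^{1/(2k-1)}\le K\le R^{2k/3-1}$. Put
\[
Z_K:=R^{1/2}K^{-1/6}(RK)^{1/(3k)}.
\]
Then
\[
T_K\ll R^\ep\Bigl\{Z_K\Bigl(1+\frac{K\D}R\Bigr)^{1/3}+R^{-(k-2)/k}\D\Bigr\}.
\]
\end{proposition}

We may suppose that $R$ is large. The quantity $\D$ is unchanged if we replace $f$ by $-f$, or add to it a constant or an integer multiple of $x$. So it suffices to treat $w=0$ in the definition of $T_K$, with $f''>0$ and $f'=O(1)$. Put $\alpha:=k-2$ and
\begin{equation}\label{params}
\begin{gathered}
\varphi:=(RK)^{-1/k},\qquad \ell:=R\varphi,\qquad \delta:=\varphi^{\alpha}=\frac1{RK\varphi^2},\\
V:=\frac1{R^2\varphi^3},\qquad\mu=\frac\delta V=\frac{R\varphi}K,\qquad\nu:=\frac V{\delta^2}=K^2\varphi.
\end{gathered}
\end{equation}
The two restrictions on $K$ say that $\nu\ge1$ and $V\le1$.

For $x\in I$, let $\kappa=\kappa(x):=(Rf''(x)/2)^{1/3}$, so that $\kappa\asymp1$. Let $\Lambda_x$ be the image of $\Z^2$ under
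\begin{equation}\label{affine}
(n,m)\mapsto(s,y)=\Bigl(\frac{\kappa(n-x)}{\ell},\ \frac{m-f(x)-f'(x)(n-x)}{\kappa R\varphi^2}\Bigr).
\end{equation}
This is a grid of covolume $V$. Its lattice is $L_x=\sqrt V\,h_t\Z^2$, where $t=f'(x)$ and
\[
h_t:=\begin{pmatrix}\kappa\varphi^{1/2}&0\\0&\kappa^{-1}\varphi^{-1/2}\end{pmatrix}\begin{pmatrix}1&0\\-t&1\end{pmatrix}.
\]
The slope $t$ runs over a bounded interval, $dx\asymp R\,dt$, and $\kappa$ is H\"older continuous of order $\alpha$ as a function of $t$, with constant $O(1)$.

Let $\mathcal U:=\{g\in SL_2(\R):\|g-1\|\le\delta\}$, the norm being the operator norm. Its Haar measure is $|\mathcal U|\asymp\delta^3$. The next lemma says that the lattices $L_x$ do not cluster at the scale $\delta$.

\begin{lemma}\label{spacing}
For every measurable function $S\ge0$ on the lattices of covolume $V$,
\[
\frac1R\int_I\frac1{|\mathcal U|}\int_{\mathcal U}S(gL_x)\,dg\,dx\ll\Bigl(\log R\int S(L)^2\,dL\Bigr)^{1/2}.
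\]
\end{lemma}

\begin{proof}
Identify these lattices with the points of $SL_2(\R)/\Gamma$, where $\Gamma=SL_2(\Z)$. By unfolding, the left side is $O(\delta^{-3}\int S\omega\,dL)$, where
\[
\omega(h):=\int\sum_{\gamma\in\Gamma}\mathbf 1_{\mathcal U}(h\gamma h_t^{-1})\,dt.
\]
Unfolding again gives $\int\omega^2\,dL\ll\delta^3\Sigma$, with
\[
\Sigma:=\sum_{\gamma\in\Gamma}\operatorname{meas}\{(t,t'):h_{t'}\gamma h_t^{-1}\in\mathcal U^{-1}\mathcal U\}.
\]
By the Cauchy--Schwarz inequality, it is enough to prove that $\Sigma\ll\delta^3\log R$.

Write $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$, and let $\kappa,\kappa'$ belong to $t,t'$. Then
\[
h_{t'}\gamma h_t^{-1}=\begin{pmatrix}\dfrac{\kappa'}{\kappa}(a+bt)&\kappa\kappa'\varphi b\\[2ex]\dfrac{c+dt-t'(a+bt)}{\kappa\kappa'\varphi}&\dfrac\kappa{\kappa'}(d-bt')\end{pmatrix}.
\]
If this matrix is within $O(\delta)$ of the identity, then $b\ll\delta/\varphi$, $d-bt'\asymp1$, and
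\begin{equation}\label{coincide}
a+bt=\frac{\kappa}{\kappa'}+O(\delta)\asymp1,\qquad t'=\frac{c+dt}{a+bt}+O(\delta\varphi).
\end{equation}
In particular, $\gamma$ and $t$ confine $t'$ to an interval of length $O(\delta\varphi)$. There are $O(1)$ possible matrices with $b=0$. They contribute $O(\delta\varphi)$, which is $O(\delta^3)$ since $\alpha\le\frac12$.

Now fix $b\ne0$. We have $a,d\ll|b|$ and $ad\equiv1\pmod b$, so there are $O(|b|)$ possible matrices. Let $(t_1,t_1')$ and $(t_2,t_2')$ satisfy \eqref{coincide} for the same matrix. The second relation gives $t_1'-t_2'\ll|t_1-t_2|+\delta\varphi$. The first relation, with the H\"older continuity of $\kappa$ and $\varphi^\alpha=\delta$, then gives
\[
|b|\,|t_1-t_2|\ll\delta+|t_1-t_2|^\alpha.
\]
So $t$ lies in an interval of length $O(\delta/|b|+|b|^{-1/(1-\alpha)})$. Since $\delta/\varphi=\varphi^{\alpha-1}$ and $\alpha\le\frac12$, these matrices contribute
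\[
\ll\delta\varphi\sum_{1\le b\ll\delta/\varphi}\bigl(\delta+b^{-\alpha/(1-\alpha)}\bigr)\ll\delta\varphi\cdot\varphi^{2\alpha-1}\log R=\delta^3\log R.\qedhere
\]
\end{proof}

From now on $G$, $M$ and $S$ are the functions of Section \ref{moment}, with a constant $C_0$ exceeding $2\kappa+2$ and $2/\kappa$ for all $x$. Choose a constant $C_1$ exceeding $5C_0/\kappa$ for all $x$, and let $I^*$ be the set of $x$ with $[x-C_1\ell,x+C_1\ell]\subset I$. Fix a smooth $\chi\ge0$ of integral $1$, supported in $[-1,1]$. For $x\in I^*$, put
\begin{align*}
F(x)&:=\sum_{n,m}\chi\Bigl(\frac{n-x}\ell\Bigr)\psi\bigl(K(m-f(n))\bigr),\\
M_x&:=\mu Y(L_x)^2+\sum_{|n-x|\le C_1\ell}\ \sum_m\bigl(1+K|m-f(n)|\bigr)^{-2}.
\end{align*}

\begin{lemma}\label{local}
For $x\in I^*$ and $g\in\mathcal U$,
\[
F(x)\ll\nu^{1/6}\bigl(Y(L_x)^2M_x\,S(gL_x)\bigr)^{1/3}+\delta M_x.
\]
\end{lemma}

\begin{proof}
By \eqref{hyp}, the map \eqref{affine} takes the graph of $f$ to a curve $y=s^2+\delta\eta(s)$, with $\eta,\eta'\ll1$ for $|s|\le5C_0$. Writing $r=(y-s^2)/\delta$, we have $K(m-f(n))=\kappa(r-\eta(s))$. Hence
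\[
F(x)=\sum_{(s,y)\in\Lambda_x}\Phi(s,r),\qquad\Phi(s,r):=\chi(s/\kappa)\,\psi\bigl(\kappa(r-\eta(s))\bigr).
\]
Let $|v|\le\delta$ and $\Lambda':=g\Lambda_x+v$. We first show that
\begin{equation}\label{stable}
M(\Lambda')\ll M_x,\qquad F(x)\ll G(\Lambda')+\delta M_x.
\end{equation}

Write $(s',y')=g(s,y)+v$ and $r'=(y'-s'^2)/\delta$. Call a point \emph{near} if $|s'|\le4C_0$ and $|r'|\le1/\delta$. The difference $(s,y)-(s',y')$ is $\delta$ times an affine function of $(s',y')$ with bounded coefficients. Substituting $y'=s'^2+\delta r'$, we find that at near points
\begin{equation}\label{coords}
s=\sigma(s')+O(\delta^2|r'|),\qquad r=r'+\beta(s')+O(\delta|r'|),
\end{equation}
where $\sigma$ and $\beta$ are polynomials of bounded degree with bounded coefficients, and $\sigma(s')=s'+O(\delta)$.

Near points thus have $|s|\le5C_0$ and $1+|r|\ll1+|r'|$, and they contribute $O(M_x)$ to $M(\Lambda')$. Since $V\le1$, a unit square contains $O(Y(L_x)^2/V)$ points of $\Lambda'$. So the remaining points contribute $O(\delta^2Y(L_x)^2/V)$, which is also $O(M_x)$. As $Y(gL_x)\asymp Y(L_x)$, the first half of \eqref{stable} follows.

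Put $\Phi_1(s',r'):=\Phi(\sigma(s'),r'+\beta(s'))$ for $|s'|\le4C_0$, and $\Phi_1:=0$ elsewhere. This is a bounded multiple of a member of $\mathcal A$. By \eqref{coords}, at near points
\[
\Phi(s,r)=\Phi_1(s',r')+O\bigl(\delta(1+|r'|)^{-2}\bigr).
\]
At any other point, $\Phi(s,r)$ vanishes unless $|r|\gg1/\delta$, and $\Phi_1(s',r')$ vanishes unless $|r'|>1/\delta$. By the decay of $\psi$, such points contribute $O(\delta M_x)$ and $O(\delta M(\Lambda'))$ to the respective sums. This completes the proof of \eqref{stable}.

Now let $v$ range over the open disc of radius $\min(\delta,\lambda(gL_x)/2)$. This disc injects into $\R^2/gL_x$, and it covers a proportion
\[
\gg\min\bigl(\nu^{-1},Y(L_x)^{-2}\bigr)\gg\nu^{-1}Y(L_x)^{-2}
\]
of that torus. By \eqref{defS}, it contains a point $v$ for which
\[
G(\Lambda')^6\ll\nu\,Y(L_x)^4M(\Lambda')^2S(gL_x)^2.
\]
The lemma follows from this and \eqref{stable}.
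\end{proof}

\begin{proof}[Proof of Proposition \textup{\ref{key}}]
Since $\int\chi=1$ and $\ell\ge1$,
\[
\sum_{n\in I}\sum_m\psi\bigl(K(m-f(n))\bigr)=\frac1\varphi\int_{I^*}F(x)\,\frac{dx}R+O(\ell).
\]
Lemma \ref{heights}, applied to $\Z^2$ with $d=\varphi$, gives
\[
\int_{I^*}Y(L_x)^2\,\frac{dx}R\ll\log R.
\]
By this and \eqref{near},
\[
\int_{I^*}M_x\,\frac{dx}R\ll\mu\log R+\varphi\Bigl(\frac RK+\D\Bigr)\ll\mu\Bigl(1+\frac{K\D}R\Bigr)\log R.
\]
By Lemma \ref{spacing} and Theorem \ref{mean}, the mean of $S(gL_x)$ over $g\in\mathcal U$ has integral $O(R^\ep\mu^{1/2})$ with respect to $dx/R$.

Average Lemma \ref{local} over $g$ and $x$, and apply H\"older's inequality with three equal exponents. We obtain
\[
T_K\ll R^\ep\Bigl\{\varphi^{-1}\nu^{1/6}\mu^{1/2}\Bigl(1+\frac{K\D}R\Bigr)^{1/3}+\delta\Bigl(\frac RK+\D\Bigr)\Bigr\}+\ell.
\]
By \eqref{params},
\[
\varphi^{-1}\nu^{1/6}\mu^{1/2}=Z_K=\varphi^{-1}\nu^{-1/3}\delta^{-1/2}.
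\]
Hence $\delta R/K=\varphi^{-1}\nu^{-1}\le Z_K$. Since $k\le5/2$, we also have
\[
\ell\le R^{3/5}K^{-2/5}\le R^{19/30}K^{-1/30}\le Z_K.
\]
Finally, $\delta\le R^{-(k-2)/k}$.
\end{proof}

\begin{proof}[Proof of Theorem \textup{\ref{main}}]
Put $\vartheta:=k/(2k-1)$ and $K_0:=R^{1/(2k-1)}$, and take $H=R^{1-\vartheta}$ in \eqref{smoothing}. The inequality $1-\vartheta<2k/3-1$ is equivalent to $(4k-3)(k-2)>0$, so Proposition \ref{key} applies for $K_0\le K\le2H$. The quantity $Z_K$ decreases with $K$, and $Z_{K_0}=R^\vartheta$. For $K<K_0$, \eqref{Texp} and \eqref{second} give $T_K\ll(RK_0)^{1/2}=R^\vartheta$. Therefore
\begin{equation}\label{bootstrap}
\D\ll R^\ep\bigl\{R^\vartheta(1+R^{-\vartheta}\D)^{1/3}+R^{-(k-2)/k}\D\bigr\}.
\end{equation}
For small $\ep$ and large $R$, the last term can be absorbed into the left side. What remains implies that $\D\ll R^{\vartheta+3\ep/2}$.
\end{proof}

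\begin{proof}[Proof of Corollary \textup{\ref{domains}}]
Take a finite smooth partition of unity on a neighborhood of $\Omega$. We may arrange that each member $\chi$ is either supported inside $\Omega$, or supported in a rectangle in which, after a symmetry of $\Z^2$, $\Omega$ is the region below a graph. Members of the first kind contribute $O(1)$ to $E_\Omega(R)$, by Poisson's formula.

For a member of the second kind, the dilated graph $y=f(x)$ satisfies \eqref{hyp}. Euler's summation formula gives
\[
\sum_{m\le f(n)}\chi\Bigl(\frac nR,\frac mR\Bigr)=\int_{-\infty}^{f(n)}\chi\Bigl(\frac nR,\frac yR\Bigr)dy-\chi\Bigl(\frac nR,\frac{f(n)}R\Bigr)\rho(f(n))+O\Bigl(\frac1R\Bigr).
\]
As a function of $n$, the integral has compact support and second derivative $O(1/R)$. Its sum over $n$ therefore differs from its integral by $O(1)$. Partial summation in the second term now yields
\begin{equation}\label{reduction}
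E_\Omega(R)\ll1+\max_{f,I}\D(f,I),
\end{equation}
where $f$ runs over the finitely many graphs and $I$ over the subintervals of their domains. Apply Theorem \ref{main}.
\end{proof}

\section{Proof of Theorem \ref{circle}}\label{proofcircle}

Put $R=\sqrt x$ and $\vartheta:=281/450$. By \eqref{reduction}, it suffices to prove that $\D(f,I)\ll R^{\vartheta+\ep}$ for
\[
f(u)=-\sqrt{R^2-u^2},\qquad I\subset[-\tfrac45R,\tfrac45R].
\]
We use \eqref{smoothing} with $H=R^{1-\vartheta}$, and Proposition \ref{key} with $k=5/2$. For $R^{4/15}\le K\le2H$ the proposition applies, and
\[
Z_K=R^{19/30}K^{-1/30}\le R^{\vartheta}.
\]
We shall show that
\begin{equation}\label{low}
\sum_{n\in I}e(hf(n))\ll R^{\vartheta+\ep}\qquad(1\le h\le2R^{4/15}).
\end{equation}
By \eqref{Texp}, this covers the remaining values of $K$. Then \eqref{bootstrap} holds with the present $\vartheta$, and the theorem follows.

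Apply \eqref{Bprocess} with $g=hf$. We have $g(x_j)-jx_j=-R\sqrt{h^2+j^2}$. The factor $g''(x_j)^{-1/2}$ is $O((R/h)^{1/2})$ and is monotonic on each side of $j=0$. So the sum in \eqref{low} is
\[
\ll\Bigl(\frac Rh\Bigr)^{1/2}\Bigl(1+\max_{J\subset[-2h,2h]}\Bigl|\sum_{j\in J}e\bigl(R\sqrt{h^2+j^2}\bigr)\Bigr|\Bigr),
\]
where $J$ runs over intervals. The sixth derivative of the new phase is
\[
\frac{45R}{h^5}\cdot\frac{8t^4-12t^2+1}{(1+t^2)^{11/2}},\qquad t=\frac jh,
\]
and its zeros are simple. We divide $J$ dyadically according to the distance from these zeros. Apart from $O(1)$ integers, this gives $O(\log 2h)$ intervals. Each has length at most some $N$ with $1\le N\ll h$, and on it the sixth derivative has modulus $\asymp RN/h^6$. By \eqref{sixth},
\[
\sum_{j\in J}e\bigl(R\sqrt{h^2+j^2}\bigr)\ll R^\ep\bigl(R^{1/30}h^{5/6}+h^{29/30}+R^{-1/90}h^{89/90}\bigr).
\]
The third term is at most the second, because $h^2\le R$. Hence
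\[
\sum_{n\in I}e(hf(n))\ll R^\ep\bigl(R^{8/15}h^{1/3}+R^{1/2}h^{7/15}\bigr)\ll R^\ep\bigl(R^{280/450}+R^{281/450}\bigr).
\]
This is \eqref{low}, and Theorem \ref{circle} is proved.\qed

\section{Proof of Theorem \ref{sharp}}\label{proofsharp}

Put $\vartheta:=k/(2k-1)$. Let $\mathfrak B$ be a small open ball about $0$ in the closure of $C_c^\infty(-\frac12,\frac12)$ under the $C^k$ norm. For $u\in\mathfrak B$, let $\Omega_u$ be the unit disc with its upper boundary replaced by $y=\sqrt{1-x^2}+u(x)$. This set is convex, and its boundary is of class $C^k$ with positive curvature. We write $E_u$ for $E_{\Omega_u}$.

We claim that, for each $u_*\in\mathfrak B\cap C_c^\infty(-\frac12,\frac12)$ and all large $R$, there is a $u$ with
\begin{equation}\label{claim}
\|u-u_*\|_{C^k}=o(1),\qquad|E_u(R)|\gg R^\vartheta(\log R)^{-1/2}.
\end{equation}
Grant this for the moment. A slight increase in $R$ leaves the number of lattice points unchanged and removes all of them from the boundary. The count is then unchanged by small perturbations of $u$. Consequently, for every $j$, the set of $u$ such that $|E_u(R)|>jR^\vartheta/\log R$ for some $R\ge j$ contains a dense open subset of $\mathfrak B$. Baire's theorem then gives Theorem \ref{sharp}.

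To prove \eqref{claim}, put
\[
f(x):=\sqrt{R^2-x^2}+Ru_*(x/R),\qquad K:=R^{1/(2k-1)}/\log R.
\]
There are $\asymp K^2$ reduced fractions $\xi=a/q$ such that $\frac54K\le q\le\frac74K$ and $\xi=f'(x_\xi)$ for some $|x_\xi|\le R/8$. Let $\ell:=cR/K^2$, with $c>0$ so small that
\[
|f'(x)-\xi|\le\frac1{8K^2}\qquad(|x-x_\xi|\le\ell).
\]
These intervals about the points $x_\xi$ are disjoint.

Fix $b\in C_c^\infty(-\frac12,\frac12)$ equal to $1$ on $[-\frac14,\frac14]$. With numbers $w_\xi\in[0,1/q]$ to be chosen, define
\[
f_i(x):=f(x)+\sum_{\xi=a/q}\Bigl(w_\xi+\frac i{2q}\Bigr)b\Bigl(\frac{x-x_\xi}\ell\Bigr)\qquad(i=0,1).
\]
For $0\le w\le1$, the graph of $f_i(x)+wb(x/R)$ is the upper boundary of $R\Omega_u$ for some $u=u_{i,w}$, and
\[
\|u_{i,w}-u_*\|_{C^k}\ll K^{2k-1}/R=o(1).
\]
The function $f_1-f_0$ is supported in $|x|\le R/4$ and has total variation $O(K)$. Counting lattice points by columns, we find that
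\[
E_{u_{1,w}}(R)-E_{u_{0,w}}(R)=\sum_{|n|\le R/4}\bigl\{\rho(f_0(n)+w)-\rho(f_1(n)+w)\bigr\}+O(K).
\]

Choose $\beta\in C_c^\infty(1,2)$ with $\beta\ge0$, and $\beta\ge1$ on $[\frac54,\frac74]$. The function $\sum_h\beta(h/K)e(-hw)$ has bounded norm in $L^1(0,1)$. Integrating against it, we obtain
\begin{equation}\label{lower}
K+\sup_{i,w}|E_{u_{i,w}}(R)|\gg\Bigl|\sum_h\frac{\beta(h/K)}h\sum_\xi\sum_na_{\xi,h}(n)e(hf(n))\Bigr|,
\end{equation}
where, with $b_\xi(x):=b((x-x_\xi)/\ell)$,
\[
a_{\xi,h}:=e(hw_\xi b_\xi)\Bigl(1-e\Bigl(\frac{hb_\xi}{2q}\Bigr)\Bigr).
\]
This amplitude is supported in $|x-x_\xi|\le\ell$, and its $p$th derivative is $O_p(\ell^{-p})$. By Poisson's formula, the sum over $n$ equals
\[
\sum_{j\in\Z}\int a_{\xi,h}(x)e(hf(x)-jx)\,dx.
\]

Suppose that $(h,j)\ne(q,a)$. Since $h<2K<2q$, we have $|j/h-\xi|\ge1/(4K^2)$. On the support of the amplitude, therefore,
\[
|hf'-j|\gg|h\xi-j|\gg1/K.
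\]
The ratio $\ell/K=cR/K^3$ exceeds a positive power of $R$. Repeated integration by parts shows that all these terms together contribute $O(1)$ to \eqref{lower}.

For $(h,j)=(q,a)$, we have $\ell^2q|f''|\asymp R/K^3\to\infty$, and stationary phase gives the value
\[
(2+o(1))\,\frac{e\bigl(qw_\xi+qf(x_\xi)-ax_\xi-\frac18\bigr)}{\sqrt{q|f''(x_\xi)|}},
\]
uniformly in $\xi$. Choose each $w_\xi$ so that the numerator equals $1$. The right side of \eqref{lower} is then
\[
\gg K^2\cdot K^{-1}(R/K)^{1/2}=R^\vartheta(\log R)^{-1/2}.
\]
Since $K$ is of smaller order, \eqref{claim} follows.\qed

\section{Concluding Remarks and Further Possible Work}\label{conclusion}

The conjecture $E(x)=O(x^{1/4+\ep})$ remains open. For $k=5/2$, the quantities $Z_K$ and $R/K$ agree at $K=R^{11/29}$. Thus Proposition \ref{key} would lead to the exponent $9/29=0.31034\ldots$ in Theorem \ref{circle} if equally good estimates were available for smaller $K$. We do not have such estimates. Theorem \ref{sharp} shows that any proof of them must use more than $C^{5/2}$ smoothness.

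It is natural to ask whether $k/(2k-1)$ is the correct exponent for every $k>2$. This would imply the conjecture for the circle. In our proof, the restriction $k\le5/2$ comes from Lemma \ref{spacing}.

We have not treated the Dirichlet divisor problem. It calls for a version of Proposition \ref{key} in which $f'$ ranges over a long interval, so that many more matrices with $b=0$ enter Lemma \ref{spacing}.

\end{document}
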